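\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\parskip \medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\topic}[1]{\par\medskip\noindent{\bf #1}\par\nopagebreak\noindent}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\operatorname{\mathbf E}}
\newcommand{\1}{\mathbf 1}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tn}[1]{\|#1\|_\theta}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dom}{\operatorname{dom}}
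\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Wave Packets among Mobile Impurities:\\
Diffusion and Self-Averaging in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A quantum particle hops on $\Z^d$ in a random potential whose values are
exchanged between neighboring sites at a constant rate. The basic example
is a potential given by the symmetric exclusion process. A bounded static
ergodic potential may be added. For $d\le2$ the time correlations of this
environment are not integrable, and regions where it is constant persist
with probabilities that decay slower than exponentially. We prove that
the particle diffuses in every dimension, for every nonzero coupling and
every exchange rate. Without any averaging over the environment, its
rescaled position distribution converges in probability to a
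nondegenerate Gaussian, and its mean square displacement is asymptotically
linear. The proof combines a local decoherence estimate with a multi-scale
bound on the regions where that estimate gives no information.
\newline
MSC 2020 \emph{subject classifications.}
Primary 82C44; Secondary 60K35, 60K37, 81Q10.
\end{abstract}

\section{Introduction}

A static random potential can localize a quantum particle forever. If the
potential changes in time, one expects the particle to lose its phase
memory and to diffuse. Kang and Schenker~\cite{KS} and Schenker~\cite{S}
proved this for the averaged position distribution, assuming that the
potential is a Markov process with a spectral gap.

That assumption excludes a very simple source of time dependence, namely
impurities that move. Their number is conserved, so they have no spectral
gap, and their time correlations decay only like $t^{-d/2}$. Moreover, a
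region without impurities feels no noise at all until some arrive from
outside. In dimensions one and two such regions are known to obstruct
exponential loss of phase memory in related models~\cite{MJKG,2D}. We show
that diffusion holds nonetheless. We treat two quantities: the
\emph{position distribution} in a single realization of the environment,
and the \emph{mean square displacement}.

The model and the theorems come first. Earlier work is discussed in
Section~\ref{sec:related}.

\topic{The stirred potential model}
Let $\nu$ be a probability measure on $[-1,1]$ with variance
$\varsigma^2>0$, and let $(\eta_0(x))_{x\in\Z^d}$ be i.i.d.\ with law $\nu$.
Each nearest-neighbor bond carries an independent Poisson clock of rate
$\gamma>0$. When the clock rings, the values at the two ends of the bond
are exchanged. This defines the stationary \emph{stirring process}
$(\eta_t)_{t\ge0}$. If $\nu$ is a Bernoulli law, it is the symmetric simple
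exclusion process.

Let $(\xi(x))_{x\in\Z^d}$ be a stationary ergodic field with values in a
bounded interval $[-K,K]$, independent of the stirring process. The case
$\xi\equiv0$ is allowed. For $\omega=(\xi,\eta)$ and a real coupling
$\lambda\ne0$, set
\[
 (H(\omega)\psi)(x)=\sum_e\psi(x+e)+\big(\xi(x)+\lambda\eta(x)\big)\psi(x).
\]
Throughout, $e$ ranges over the $2d$ unit vectors of $\Z^d$. We write
$\omega_t=(\xi,\eta_t)$ and consider
\[
 i\,\partial_t\psi_t=H(\omega_t)\psi_t ,
\]
where $\psi_0$ is a deterministic unit vector in $\ell^2(\Z^d)$. The
operators $H(\omega)$ are uniformly bounded, so $\psi_t=U_t\psi_0$ for a
random unitary propagator $U_t$.

\topic{Statement of results}
{\bf Position distribution.}\ \
The numbers $|\psi_t(x)|^2$ form a random probability measure on $\Z^d$.
In Section~\ref{sec:clt} we show that it becomes deterministic and Gaussian
on the diffusive scale.

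\begin{theorem}\label{thm:clt}
For all $d\ge1$, $\lambda\ne0$, $\gamma>0$, and all $\nu$ and $\xi$ as
above, there is a deterministic positive definite $d\times d$ matrix $D$
with the following property. For every unit vector $\psi_0\in\ell^2(\Z^d)$
and every bounded continuous $h:\R^d\to\R$,
\[
 \sum_{x\in\Z^d}h\Big(\frac{x}{\sqrt t}\Big)|\psi_t(x)|^2
 \longrightarrow
 \int_{\R^d}h(y)\,\frac{e^{-y\cdot D^{-1}y/2}}{\sqrt{(2\pi)^d\det D}}\,dy
 \qquad\text{in probability as }t\to\infty .
\]
\end{theorem}

\begin{remark}
By bounded convergence, the same limit holds for the averaged distribution
$\E|\psi_t(x)|^2$. No smallness or largeness is assumed. For example, take
$d=1$ and $\xi$ i.i.d., so that the static operator is localized. An
arbitrarily dilute, slow and weakly coupled gas of mobile impurities then
makes the particle diffuse.
\end{remark}

\noindent{\bf Mean square displacement.}\ \
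Weak convergence leaves room for a small amount of mass to travel far, for
instance through large empty regions. In Section~\ref{sec:msd} we show that
this does not affect the second moment.

\begin{theorem}\label{thm:msd}
In the setting of Theorem~\ref{thm:clt}, let $\psi_0$ have finite support.
Then for every $\kappa\in\R^d$,
\[
 \lim_{t\to\infty}\frac1t\sum_x(\kappa\cdot x)^2\E|\psi_t(x)|^2
 =\kappa\cdot D\kappa .
\]
\end{theorem}

We outline the proof. An exchange of two \emph{different} values changes
the potential and damps the off-diagonal entries of an observable. This is
Proposition~\ref{pro:dec}. It gives no information where the configuration
is locally constant, and for $d\le2$ it does not imply a uniform damping
estimate (Remark~\ref{rem:nogap}). It is still strong enough to produce a
corrector, as a weak limit in a space with a degenerate norm.

The difficulty is to show that this corrector is unique and that no energy
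is lost in the limit. For this we must cut off the nearly constant regions.
The cutoff creates an error which is the product of a large diagonal entry
and a small off-diagonal one, and in dimension one the Cauchy--Schwarz
inequality loses a power of the scale. Our main estimate,
Proposition~\ref{pro:density}, recovers that power. It locates the scale at
which the configuration becomes depleted and shows that \emph{both} factors
are small on that event. The energy identity, Proposition~\ref{pro:energy},
follows. A martingale argument then gives Theorem~\ref{thm:clt}.

\section{Motivation and related work}\label{sec:related}

For a potential that is white noise in time, diffusion goes back to
Ovchinnikov and Erikhman~\cite{OE}. Pillet~\cite{P} introduced the augmented
Hilbert space for Markov potentials, and Tcheremchantsev~\cite{T} bounded the
position moments up to logarithmic factors. Kang and Schenker~\cite{KS}
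proved a central limit theorem for the averaged distribution. It was extended
to a static random background in~\cite{S} and to a periodic one
in~\cite{STZ}. These three theorems assume a spectral gap. We use the
Fourier-transformed augmented space of~\cite{KS,S}, in the Heisenberg picture.

Environments with \emph{power-law correlations} were treated by De Roeck
and Fr\"ohlich~\cite{DF} for $d\ge4$ and by De Roeck and Kupiainen~\cite{DK}
for $d\ge3$. They consider a heavy particle weakly coupled to a Bose field
whose time correlations are integrable. Their bath reacts to the particle
and ours does not, so neither result contains the other. We know of no
earlier proof of quantum diffusion in a conservative lattice gas in
dimension one or two.

The results above concern averages. Schenker~\cite{S} points out that
convergence \emph{without averaging} is open for his model, even in law, and
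conjectures almost sure convergence~\cite[Conjecture~1.3]{S}.
Theorem~\ref{thm:clt} gives convergence in probability for the stirred
model. We do not prove almost sure convergence.

The obstruction in low dimensions is familiar from \emph{detection}
problems. In a Poisson system of diffusing particles, a fixed ball stays
empty up to time $t$ with probability $\exp(-\Theta(\sqrt t))$ for $d=1$ and
$\exp(-\Theta(t/\log t))$ for $d=2$; see Peres, Sinclair, Sousi and
Stauffer~\cite{PSSS} and the references there. McCulloch, Jacoby, von
Keyserlingk and Gopalakrishnan~\cite{MJKG} argue that such voids make
dephasing subexponential in one-dimensional quantum systems with a
conservation law. Dimension two is studied in~\cite{2D}.

Several of our tools are borrowed. Following a density condition through
nested cubes, with a summable loss from one scale to the next, is a device
from the multi-scale analysis of moving particles~\cite{KeS,PSSS}. We use it
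inside a Dirichlet form estimate. The exchange estimate of
Lemma~\ref{lem:exchange} and the integration by parts in
Lemma~\ref{lem:rare} are standard in hydrodynamic limits~\cite{KL}.
Proposition~\ref{pro:dec} is a commutator estimate of hypocoercive
type~\cite{V}. Correctors and martingale approximation come from Kipnis and
Varadhan~\cite{KV}. Proving an energy identity is also the central step for
diffusions and walks with divergence-free drift~\cite{O,KT}.

\section{Observables}\label{sec:obs}

This section sets up the Hilbert space of observables and the associated
martingales. We write $X\lesssim Y$ if $X\le CY$, where $C$ may depend on
$d,\nu,\gamma,\lambda,K$, and on $\delta$, $\kappa$ and $\psi_0$ when these
are present.

Let $\mu$ be the law of $\omega_0$. Expectation under $\mu$ is also denoted
by $\E$. The shifts $(\tau_a\omega)(y)=\omega(y+a)$ preserve $\mu$. They
act ergodically, because $\xi$ is ergodic and $\eta$ is i.i.d.\ and
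independent of $\xi$. Let $\sigma_{y,y'}$ exchange $\eta(y)$ and $\eta(y')$,
leaving $\xi$ unchanged. For a bond $b$ put $\nabla_bF=F\circ\sigma_b-F$.

A \emph{kernel} is an element $v=(v(x))_{x\in\Z^d}$ of
$\cH=\ell^2(\Z^d;L^2(\mu))$. Norms and inner products are those of $\cH$,
$L^2(\mu)$ or $\ell^2$, according to context. Inner products are antilinear
in the first argument. For scalar functions and for kernels, define
\[
 \cE(u,v)=\frac\gamma2\sum_b\ip{\nabla_bu}{\nabla_bv},\qquad
 \cE(v)=\cE(v,v).
\]
Let $\cD$ be the set of square integrable $v$ with $\cE(v)<\infty$, and let
$B\ge0$ be the self-adjoint operator of this form. A kernel is \emph{local}
if it is bounded, vanishes for all but finitely many $x$, and depends on
finitely many coordinates of $\eta$. Local kernels form a core for $B$, and
$B=-\gamma\sum_b\nabla_b$ on them (Lemma~\ref{lem:core}).

We call $v(0)$ the diagonal entry of $v$, and $v^\circ=v\1_{\{x\ne0\}}$ its
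off-diagonal part. Let $I$ be the kernel $I(x)=\1_{\{x=0\}}$. Define
\begin{gather*}
 S_ev(x)=v(x+e),\qquad T_ev(x)=v(x-e)\circ\tau_e,\\
 Vv(x)=\big(\xi(x)-\xi(0)+\lambda\eta(x)-\lambda\eta(0)\big)v(x),
\end{gather*}
and, for $k\in\R^d$,
\[
 A_k=\sum_e\big(S_e-\exp(ik\cdot e)\,T_e\big)+V,\qquad L_k=B-iA_k .
\]
Since $S_e^*=S_{-e}$ and $T_e^*=T_{-e}$, the operator $A_k$ is bounded and
self-adjoint. Hence $-L_k$ generates a contraction semigroup, and
$\Re\ip v{L_kv}=\cE(v)$ for $v\in\dom B$. We abbreviate $A=A_0$ and $L=L_0$.
For $f\in L^2(\mu)$, the kernel $A(fI)$ is supported on the unit vectors, and
\begin{equation}\label{eq:grad}
 A(fI)(e)=f-f\circ\tau_e .
\end{equation}
In particular $LI=L^*I=0$.

A local kernel $u$ defines a bounded random operator $O_k(u)$ on
$\ell^2(\Z^d)$, with matrix
\[
 O_k(u)(a+x,a)=\exp(ik\cdot a)\,u(x)\circ\tau_a .
\]
Comparing entries gives $[H,O_k(u)]=O_k(A_ku)$. Evaluating $O_k(u)$ at
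$\omega_t$, we set
\[
 Z^k_t(u)=\ip{\psi_t}{O_k(u)\psi_t},\qquad
 M^k_t(u)=Z^k_t(u)-Z^k_0(u)+\int_0^tZ^k_s(L_ku)\,ds .
\]
Note that $Z^k_t(I)=\sum_xe^{ik\cdot x}|\psi_t(x)|^2$.

\begin{lemma}\label{lem:mart}
Let $\psi_0$ have finite support and let $u$ be local. Then $M^k(u)$ is a
centered martingale, and uniformly in $k$, $t$ and $u$,
\begin{equation}\label{eq:mart}
 \E|Z^k_t(u)|^2\lesssim\|u\|^2,\qquad \E|M^k_t(u)|^2\lesssim t\,\cE(u).
\end{equation}
Moreover, for a constant $C_u$ that does not depend on $k$ or $t$,
\begin{equation}\label{eq:ipr}
 \E|M^k_t(u)|^2\le C_u\int_0^t\E\sum_x|\psi_s(x)|^4\,ds .
\end{equation}
\end{lemma}

\begin{proof}
Write $O=O_k(u)$. When bond $b$ rings, $Z^k(u)$ jumps by
$\ip{\psi}{(\nabla_bO)\psi}$. Since $u$ is local, this jump is at most a
constant times the $|\psi|^2$-mass of a fixed neighborhood of $b$. So the
possible jumps are absolutely summable, with a uniform bound. The drift of
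$Z^k(u)$ is
\[
 \gamma\sum_b\ip\psi{(\nabla_bO)\psi}+i\ip\psi{[H,O]\psi}=-Z^k(L_ku).
\]
Thus $M^k(u)$ is a martingale, and
\[
 \E|M^k_t(u)|^2
 =\gamma\int_0^t\sum_b\E\big|\ip{\psi_s}{(\nabla_bO)\psi_s}\big|^2ds .
\]
The bound on the jumps gives \eqref{eq:ipr}.

For \eqref{eq:mart} it suffices to bound $\E\|O\psi_t\|^2$ and
$\sum_b\E\|(\nabla_bO)\psi_t\|^2$. By the triangle inequality and translation
invariance we may take $\psi_0=\delta_0$. The quantity $\E|(OU_t)(y,a)|^2$
depends only on $y-a$. Its sum over a column therefore equals its sum over a
row, which gives
\[
 \E\|OU_t\delta_0\|^2=\E\|U_t^*O^*\delta_0\|^2=\E\|O^*\delta_0\|^2=\|u\|^2 .
\]
The same argument applies to $\sum_b\E|((\nabla_bO)U_t)(y,a)|^2$. It yields
$\sum_b\E\|(\nabla_bO)U_t\delta_0\|^2=\sum_b\|\nabla_bu\|^2$.
\end{proof}

By \eqref{eq:mart}, we may extend $Z^k_t$ to $\cH$ and $M^k_t$ to $\dom B$ by
continuity. The bounds \eqref{eq:mart} and the identity $\E M^k_t(u)=0$
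remain valid. The next lemma shows that the right side of \eqref{eq:ipr} is
$o(t)$.

\begin{lemma}\label{lem:spread}
If $\psi_0$ has finite support, then
$t^{-1}\int_0^t\E\sum_x|\psi_s(x)|^4\,ds\to0$ as $t\to\infty$.
\end{lemma}

\begin{proof}
By the triangle inequality in $\ell^4$ we may take $\psi_0=\delta_0$.
Identify the symmetric tensor square of $\ell^2(\Z^d)$ with $\ell^2(\cX)$,
where $\cX$ is the set of unordered pairs $p=\{x,y\}$, with $x=y$ allowed. The
vector $\Psi_t=\psi_t\otimes\psi_t$ evolves under $H_2=H\otimes1+1\otimes H$.
The diagonal entry of $H_2$ at $p$ is $\xi(p)+\lambda\eta(p)$, where
$\eta(p)=\eta(x)+\eta(y)$ and likewise for $\xi$. Its off-diagonal entries are
deterministic, and the nonzero ones define a connected graph on $\cX$.

Let $\cH_2$ be the Hilbert space of random matrices $G$ on $\cX$ such that
$G(p+a,p'+a)=G(p,p')\circ\tau_a$ and
\[
 \|G\|^2=\sum_{(p,p')\in(\cX\times\cX)/\Z^d}\E|G(p,p')|^2<\infty .
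\]
The map $A_2G=[H_2,G]$ is bounded and self-adjoint on $\cH_2$. Put
$L_2=B-iA_2$, with $B$ acting entrywise.

We claim that $L_2$ has dense range. Suppose that $L_2^*G=0$. Then
$\cE(G)=0$, so $G$ depends only on $\xi$, and $[H_2,G]=0$. The $(p,p')$ entry
of this equation says that $(\eta(p)-\eta(p'))G(p,p')$ depends only on $\xi$.
For $p\ne p'$ the first factor has positive variance, so $G(p,p')=0$. A
diagonal matrix commuting with $H_2$ has equal diagonal entries, by
connectedness. Since $\cX/\Z^d$ is infinite and $\|G\|<\infty$, we get $G=0$.
This proves the claim.

For local $G$, write $\phi_t(G)=\E\ip{\Psi_t}{G(\omega_t)\Psi_t}$. The initial
state is a basis vector, so the two arguments of Lemma~\ref{lem:mart} give
\[
 |\phi_t(G)|\le\|G\|,\qquad \int_0^t\phi_s(L_2G)\,ds=\phi_0(G)-\phi_t(G).
\]
Let $\Pi\in\cH_2$ be the projection onto the pairs $\{x,x\}$, so that
$\phi_s(\Pi)=\E\sum_x|\psi_s(x)|^4$. Then
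\[
 \frac1t\int_0^t\phi_s(\Pi)\,ds\le\|\Pi-L_2G\|+\frac{2\|G\|}t .
\]
Local matrices form a core for $L_2$, so the claim makes the first term
arbitrarily small.
\end{proof}

\section{Position distribution}\label{sec:clt}

We begin by stating three propositions and deducing Theorem~\ref{thm:clt}
from them. Their proofs occupy
Sections~\ref{sec:dec}--\ref{sec:energy}.

Fix a unit vector $e_1$. Write $\nabla=\nabla_{\{0,e_1\}}$ and
$\theta=\eta(e_1)-\eta(0)$. For a scalar function or a kernel $j\in\cD$, set
\[
 \tn j^2=\|\theta j\|^2+\cE(j).
\]
For a kernel $v\in\cD$, set
\[
 \cN(v)^2=\cE(v)+\tn{v^\circ}^2+\sum_e\tn{v(0)\circ\tau_e-v(0)}^2 .
\]
If $\cN(v)=0$, then $v$ depends only on $\xi$ and is therefore independent of
$\theta$. Hence $v^\circ=0$ and $v(0)$ is shift invariant. By ergodicity,
\begin{equation}\label{eq:null}
 \cN(v)=0\quad\text{if and only if}\quad v\in\mathbb CI .
\end{equation}

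The first proposition is the decoherence estimate.

\begin{proposition}\label{pro:dec}
For every $v\in\dom B$,
\[
 \tn{v^\circ}\lesssim\cE(v)^{1/2}+\|\nabla Lv\|
 \qquad\text{and}\qquad
 \cN(v)\lesssim\cE(v)^{1/2}+\|Lv\| .
\]
\end{proposition}

\begin{remark}\label{rem:nogap}
For the exclusion process in dimension $d\le2$, the norm $\tn j$ does not
control $\|j\|$. Let $\rho$ be the density. Choose
$\alpha:\Z^d\to[0,\pi/2]$ that vanishes at $0$ and $e_1$ and equals
$\arcsin\sqrt\rho$ outside a finite set. Let $j\ge0$ be such that $j^2$ is
the Radon--Nikodym derivative of the product law with site densities
$\sin^2\alpha(x)$. Then $\|j\|=1$, $\theta j=0$ and
$\cE(j)=\gamma\sum_{\{x,y\}}\sin^2(\alpha(x)-\alpha(y))$, where the sum is
over bonds. By recurrence, this can be made arbitrarily small.
\end{remark}

The second proposition replaces the missing bound. A \emph{cube of side} $N$
is a translate of $\{1,\dots,N\}^d$. For a cube $Q$, let
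\begin{equation}\label{eq:var}
 \Var_Q=\frac1{|Q|}\sum_{y\in Q}\eta(y)^2
        -\Big(\frac1{|Q|}\sum_{y\in Q}\eta(y)\Big)^2
       =\min_{c\in\R}\frac1{|Q|}\sum_{y\in Q}(\eta(y)-c)^2
\end{equation}
be the empirical variance of $\eta$ in $Q$. For the exclusion process it is
small exactly when $Q$ is nearly empty or nearly full.

\begin{proposition}\label{pro:density}
Fix $\delta\in(0,1)$. Let $Q$ be a cube of side $N=2^n$, let $a\in Q$, and let
$\cG=\{\Var_Q\ge\delta\}$. For all scalar $F,j\in\cD$,
\[
 \E\big[\1_\cG\,|F|\,|j\circ\tau_a|\big]
 \lesssim\big(\|\1_\cG F\|+N\,\cE(F)^{1/2}\big)\tn j .
\]
The constant does not depend on $Q$ or $a$.
\end{proposition}

Take $F=1$, $a=0$ and $\delta=\varsigma^2/2$, and let $N\to\infty$. The law of
large numbers gives
\begin{equation}\label{eq:L1}
 \E|j|\lesssim\tn j .
\end{equation}

Let $\cK$ be the Hilbert space obtained by completing $\cD/\mathbb CI$ in the
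norm $\cN$. Local kernels are dense in $\cK$. The quantities $\cE(v)$ and
$\tn{v^\circ}$ extend continuously to $\cK$. Call $r\in\cH$ a \emph{current}
if it is deterministic and supported on the unit vectors. For a current $r$,
the functional $v\mapsto\ip rv$ extends continuously to $\cK$,
by~\eqref{eq:L1}.

For $v\in\cK$ and $r\in\cH$, we write $\overline Lv=r$ if $(v,r)$ belongs to
the closure of $\{(u,Lu):u\in\dom B\}$ in $\cK\times\cH$. This closure is a
closed linear subspace, so it is also weakly closed. By continuity,
Proposition~\ref{pro:dec} holds for such pairs, with $r$ in place of $Lv$.

The third proposition is the energy identity. It is immediate for
$v\in\dom B$, but elements of $\cK$ need not be square integrable.

\begin{proposition}\label{pro:energy}
If $v\in\cK$, $r$ is a current and $\overline Lv=r$, then
$\cE(v)=\Re\ip rv$.
\end{proposition}

For $\kappa\in\R^d$, let $J=J_\kappa$ be the current with
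$J(e)=\kappa\cdot e$. We first construct the corrector.

\begin{lemma}\label{lem:corrector}
There is exactly one $u_\kappa\in\cK$ with $\overline Lu_\kappa=J_\kappa$. The
function $q(\kappa)=\ip{J_\kappa}{u_\kappa}$ is a complex-valued quadratic
form on $\R^d$, and $\Re q(\kappa)=\cE(u_\kappa)>0$ for $\kappa\ne0$. Moreover,
$u^z=(z+L)^{-1}J_\kappa$ satisfies
\begin{equation}\label{eq:kv}
 \ip{J_\kappa}{u^z}\to q(\kappa)\quad\text{and}\quad z\|u^z\|^2\to0
 \qquad\text{as }z\downarrow0 .
\end{equation}
\end{lemma}

\begin{proof}
If $\overline Lv=0$, then $\cE(v)=0$ by Proposition~\ref{pro:energy}, and so
$v=0$ by Proposition~\ref{pro:dec}. This proves uniqueness.

We have $\|Lu^z\|\le2\|J\|$. By \eqref{eq:L1} and Proposition~\ref{pro:dec},
\begin{equation}\label{eq:resenergy}
 z\|u^z\|^2+\cE(u^z)=\Re\ip J{u^z}\lesssim\cN(u^z)\lesssim\cE(u^z)^{1/2}+1 .
\end{equation}
Thus $\cN(u^z)$ and $z\|u^z\|^2$ are bounded, and $Lu^z=J-zu^z\to J$. Every
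weak limit point of $u^z$ in $\cK$ solves $\overline Lu=J$. Hence $u_\kappa$
exists and $u^z\to u_\kappa$ weakly. By uniqueness $u_\kappa$ is linear in
$\kappa$, so $q$ is a quadratic form.

Proposition~\ref{pro:energy} gives $\Re q(\kappa)=\cE(u_\kappa)$. The left side
of \eqref{eq:resenergy} therefore tends to $\cE(u_\kappa)$. Since also
$\liminf\cE(u^z)\ge\cE(u_\kappa)$, we obtain \eqref{eq:kv}.

It remains to prove positivity. For $v\in\dom B$, both $Bv(e)$ and the
expression \eqref{eq:grad} have mean zero. So, by \eqref{eq:L1},
\[
 |\E(Lv)(e)|=|\E(Av^\circ)(e)|\lesssim\tn{v^\circ}.
\]
Pass to the closure, and use Proposition~\ref{pro:dec} with $\nabla J=0$. This
gives $|\kappa\cdot e|\lesssim\cE(u_\kappa)^{1/2}$ for every $e$.
\end{proof}

Next we identify the resolvent of $L_k$ on the diffusive scale.

\begin{lemma}\label{lem:resolvent}
Fix $\kappa$ and let $c=1/(1+q(\kappa))$. For $\eps>0$ put
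\[
 k=\sqrt\eps\,\kappa,\qquad w_\eps=\eps(\eps+L_k)^{-1}I,\qquad
 v_\eps=w_\eps/\sqrt\eps .
\]
Then $\|w_\eps-cI\|^2+\cE(v_\eps-cu_\kappa)\to0$ as $\eps\to0$.
\end{lemma}

\begin{proof}
Pair the resolvent equation with $w_\eps$ and take real parts. As
$\|w_\eps\|\le1$, we get
\begin{equation}\label{eq:wenergy}
 \|w_\eps\|^2+\cE(v_\eps)=\Re\ip I{w_\eps}\le1 .
\end{equation}
Write $L_k=L-\sqrt\eps\,\Gamma_\eps$, where
\begin{equation}\label{eq:Gamma}
 \Gamma_\eps=\sum_e\frac{\exp(ik\cdot e)-1}{i\sqrt\eps}\,T_e
 \longrightarrow\Gamma=\sum_e(\kappa\cdot e)\,T_e
\end{equation}
in operator norm. We have $\Gamma I=J$, and $\Gamma_\eps^*I$ is a current that
tends to $-J$. The resolvent equation becomes
\begin{equation}\label{eq:veq}
 Lv_\eps=\Gamma_\eps w_\eps+\sqrt\eps\,(I-w_\eps).
\end{equation}
Pairing it with $I$ and using $L^*I=0$ gives
\begin{equation}\label{eq:mean}
 \ip I{w_\eps}-\ip{\Gamma_\eps^*I}{v_\eps}=1 .
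\end{equation}

By \eqref{eq:wenergy}, \eqref{eq:veq} and Proposition~\ref{pro:dec},
$\cN(v_\eps)$ stays bounded. In particular $\cN(w_\eps)\to0$. Take any
sequence $\eps\to0$ along which $w_\eps\to w$ weakly in $\cH$ and
$v_\eps\to v$ weakly in $\cK$. The seminorm $\cN$ is weakly lower
semicontinuous on $\cH$, so \eqref{eq:null} gives $w=c'I$ for some
$c'\in\mathbb C$. Then \eqref{eq:veq} gives $\overline Lv=c'J$, and so
$v=c'u_\kappa$. Finally \eqref{eq:mean} gives $c'(1+q(\kappa))=1$. We conclude
that $w_\eps\to cI$ and $v_\eps\to cu_\kappa$ weakly.

The left side of \eqref{eq:wenergy} tends to
\[
 \Re c=|c|^2\big(1+\Re q(\kappa)\big)=\|cI\|^2+\cE(cu_\kappa).
\]
Together with weak convergence, this proves the lemma.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:clt}}]
Since $U_t$ is unitary, it suffices to treat finitely supported $\psi_0$. Fix
$\kappa$ and $T>0$, and keep the notation of Lemma~\ref{lem:resolvent}.

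For any local $u$ we have
$M^k(w_\eps)=\sqrt\eps\,M^k(v_\eps-u)+\sqrt\eps\,M^k(u)$. By
Lemma~\ref{lem:mart},
\[
 \sup_{t\le T}\E|M^k_{t/\eps}(w_\eps)|^2
 \lesssim T\,\cE(v_\eps-u)
 +C_u\,\eps\int_0^{T/\eps}\E\sum_x|\psi_s(x)|^4\,ds .
\]
By Lemmas~\ref{lem:spread} and~\ref{lem:resolvent}, the right side tends to
$T\cE(cu_\kappa-u)$. Local kernels are dense in $\cK$, so the left side tends
to zero.

Let $Y^\eps_t=Z^k_{t/\eps}(I)$. We have $L_kw_\eps=\eps(I-w_\eps)$ and
$w_\eps\to cI$. The definition of $M^k$ and \eqref{eq:mart} therefore give
\[
 \sup_{t\le T}\E\Big|c\,(Y^\eps_t-Y^\eps_0)
 +(1-c)\int_0^tY^\eps_s\,ds\Big|^2\longrightarrow0 .
\]
Here $(1-c)/c=q(\kappa)$ and $Y^\eps_0\to1$. By Gronwall's inequality, for
every $t\ge0$,
\begin{equation}\label{eq:cf}
 Y^\eps_t=\sum_xe^{i\sqrt\eps\,\kappa\cdot x}|\psi_{t/\eps}(x)|^2
 \longrightarrow e^{-tq(\kappa)}\qquad\text{in mean square.}
\end{equation}
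Replacing $\kappa$ by $-\kappa$ conjugates the left side and leaves
$q(\kappa)$ unchanged. So $e^{-tq(\kappa)}$ is real for all $t$, and $q$ is
real. By Lemma~\ref{lem:corrector}, $q(\kappa)=\frac12\kappa\cdot D\kappa$ for
a positive definite matrix $D$, which does not depend on $\psi_0$.

Taking $t=1$ in \eqref{eq:cf} proves the theorem when $h$ is a trigonometric
polynomial. By L\'evy's continuity theorem, the averaged rescaled
distributions are tight. A bounded continuous $h$ can be approximated
uniformly on any compact set by trigonometric polynomials that are bounded by
$\|h\|_\infty+1$. The theorem follows.
\end{proof}

\subsection{Decoherence}\label{sec:dec}

Here we prove Proposition~\ref{pro:dec}. We start with three properties of the
norm $\tn\cdot$.

\begin{lemma}\label{lem:theta}
Let $j\in\cD$ be a scalar function or a kernel.
\begin{enumerate}
\item[\rm(a)] For every $y\in\Z^d$, we have
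 $\|(\eta(y)-\eta(0))j\|^2\lesssim|y|\,\tn j^2$.
\item[\rm(b)] If $R$ is a cube of side $M$ and $a\in R$, then
 $\|\1_{\{\Var_R\ge\delta\}}\,(j\circ\tau_a)\|^2\lesssim M\tn j^2$.
\item[\rm(c)] We have $\cE(\nabla(\theta j))+\cE(\theta^2j)\lesssim\tn j^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $y\ne0$ and $\sigma=\sigma_{e_1,y}$. Then
$\eta(y)-\eta(0)=\theta\circ\sigma$, and so
\[
 \|(\eta(y)-\eta(0))j\|\le\|(\theta j)\circ\sigma\|+2\|j-j\circ\sigma\|.
\]
The first term equals $\|\theta j\|$. Lemma~\ref{lem:exchange} bounds the
second.

(b) By translation invariance we may take $a=0$. By \eqref{eq:var},
$\Var_R\le|R|^{-1}\sum_{y\in R}(\eta(y)-\eta(0))^2$. Now apply (a).

(c) If $b$ is disjoint from $\{0,e_1\}$, then $\nabla_b$ commutes with $\nabla$
and with multiplication by $\theta$. These bonds contribute $O(\cE(j))$. There
are at most $4d$ other bonds. Each contributes $O(\|\theta j\|^2)$, because
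$\nabla_b$ and $\nabla$ have norm at most $2$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition~\ref{pro:dec}}]
Let $r=Lv$ and $p=\theta v^\circ$. The operator $\nabla$ is self-adjoint, so
pairing $Lv=r$ with $\nabla p$ gives
\[
 \cE(\nabla p,v)-i\ip p{\nabla Av}=\ip p{\nabla r}.
\]
By Lemma~\ref{lem:theta}(c),
\begin{equation}\label{eq:dec1}
 |\ip p{\nabla Av}|\lesssim\tn{v^\circ}\big(\cE(v)^{1/2}+\|\nabla r\|\big).
\end{equation}
Regard $V$ as a bounded function of $(x,\omega)$. Then
\[
 \nabla Av=(\nabla V)v+(V\circ\sigma_{0,e_1})\nabla v
 +\sum_e\big(S_e\nabla v-T_e\nabla_{\{-e,\,e_1-e\}}v\big).
\]
All terms except the first have norm $O(\cE(v)^{1/2})$. For $x\ne0$ we have
$\nabla V(x)=-\lambda\theta\,(1+\1_{\{x=e_1\}})$. Hence
$|\ip p{(\nabla V)v}|\ge|\lambda|\,\|p\|^2$. Combining this with
\eqref{eq:dec1} and $\cE(v^\circ)\le\cE(v)$, we get
\[
 \tn{v^\circ}^2\lesssim\tn{v^\circ}\big(\cE(v)^{1/2}+\|\nabla r\|\big).
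\]
This is the first inequality.

For the second, fix $e$ and let $g=v(0)\circ\tau_e-v(0)$, so that
$\cE(g)\le4\cE(v)$. By \eqref{eq:grad},
\[
 ig=r(e)-Bv(e)+i(Av^\circ)(e).
\]
Pair this with $\theta^2g$ and use Lemma~\ref{lem:theta}(c). We obtain
\[
 \tn g^2\lesssim\tn g\Big(\|r\|+\cE(v)^{1/2}+\|\theta Av^\circ\|\Big).
\]
The operators $S_{e'}$ and $V$ commute with multiplication by $\theta$. For
the remaining terms of $A$, Lemma~\ref{lem:theta}(a) gives
\[
 \|\theta T_{e'}v^\circ\|=\|(\eta(e_1-e')-\eta(-e'))v^\circ\|
 \lesssim\tn{v^\circ}.
\]
So $\|\theta Av^\circ\|\lesssim\tn{v^\circ}$, and the first inequality
completes the proof.
\end{proof}

\subsection{Depleted regions}\label{sec:density}

We now prove Proposition~\ref{pro:density}.

\topic{Proof overview}
Lemma~\ref{lem:theta}(b) and the Cauchy--Schwarz inequality give the bound
$\sqrt N\,\|\1_\cG F\|\,\tn j$. We need to remove the factor $\sqrt N$. This
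factor accounts for a depleted region of diameter about $N$ around $a$.

We follow the empirical variance along dyadic cubes shrinking from $Q$ to $a$,
and stop at the first significant drop. Suppose that this happens at side
$M$. The cube of side $M$ is not depleted, so $j$ costs only $\sqrt M$. On the
other hand, the drop is an atypical event, which can be undone by exchanges
over distance $M$. A function $F$ can concentrate on such an event only by
paying Dirichlet energy. The resulting bounds are summable over $M$.

\topic{Full proof}
The next lemma makes the statement about $F$ precise.

\begin{lemma}\label{lem:rare}
Let $R'\subset R\subset Q$ be cubes, where $R'$ has side $M/2$ and $R$ has
side $M$. Let $\zeta:[-1,1]\to[-1,1]$ be measurable, and put
\[
 Y=\frac1{|R'|}\sum_{y\in R'}\zeta(\eta(y))
   -\frac1{|R|}\sum_{y\in R}\zeta(\eta(y)).
\]
Then for every $\alpha>0$ and $F\in\cD$,
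\[
 \|\1_\cG\1_{\{Y>\alpha\}}F\|
 \lesssim\frac{\sqrt M}{\alpha}\,\cE(F)^{1/2}
 +\frac1{\alpha^2M}\,\|\1_\cG F\| .
\]
\end{lemma}

\begin{proof}
Let $h$ equal $0$ on $(-\infty,\alpha/2]$, equal $1$ on $[\alpha,\infty)$, and
be linear in between. Put $G=\1_\cG\,h(Y)F$. Take $y\in R'$ and $y'\in R$, and
let $\sigma=\sigma_{y,y'}$. The event $\cG$ is invariant under $\sigma$, and
$|Y\circ\sigma-Y|\le2/|R'|\le4/M$. By Lemma~\ref{lem:exchange},
\[
 \|G\circ\sigma-G\|\lesssim\Delta,\qquad\text{where}\quad
 \Delta=\sqrt M\,\cE(F)^{1/2}+\frac{\|\1_\cG F\|}{\alpha M}.
\]
The function $W=\zeta(\eta(y))-\zeta(\eta(y'))$ changes sign under $\sigma$.
Therefore
\[
 \E\big[W|G|^2\big]=\tfrac12\E\big[W\,(|G|^2-|G\circ\sigma|^2)\big]
 \lesssim\|G\|\,\Delta .
\]
The average of $W$ over $y$ and $y'$ is $Y$, and $Y\ge\alpha/2$ wherever
$G\ne0$. So $\alpha\|G\|^2\lesssim\|G\|\Delta$, which proves the lemma.
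\end{proof}

\begin{proof}[\textbf{Proof of Proposition~\ref{pro:density}}]
Let $\{a\}=Q_0\subset Q_1\subset\dots\subset Q_n=Q$ be the dyadic subcubes of
$Q$ that contain $a$, so that $Q_m$ has side $2^m$. Set
\[
 \alpha_m=c_0\big(2^{-m/8}+2^{-(n-m)/8}\big),
\]
where $c_0=c_0(\delta)>0$ is chosen so that $3\sum_{m=1}^n\alpha_m\le\delta/2$
for all $n$. Let
\[
 E_m=\big\{\Var_{Q_m}-\Var_{Q_{m-1}}>3\alpha_m\big\}.
\]
On $\cG$ we have $\Var_{Q_n}\ge\delta$, whereas $\Var_{Q_0}=0$. So some $E_m$
occurs, and for the largest such $m$ we have $\Var_{Q_m}\ge\delta/2$. By the
Cauchy--Schwarz inequality and Lemma~\ref{lem:theta}(b),
\begin{equation}\label{eq:scales}
 \E\big[\1_\cG|F|\,|j\circ\tau_a|\big]
 \lesssim\sum_{m=1}^n2^{m/2}\,\|\1_{\cG\cap E_m}F\|\,\tn j .
\end{equation}

On $E_m$, either the averages of $\eta$ over $Q_m$ and $Q_{m-1}$ differ by more
than $\alpha_m$, or the averages of $\eta^2$ do. Apply Lemma~\ref{lem:rare} with
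$\zeta(s)=\pm s$ and $\zeta(s)=\pm s^2$. This gives
\begin{align*}
 2^{m/2}\|\1_{\cG\cap E_m}F\|
 &\lesssim\frac{2^m}{\alpha_m}\,\cE(F)^{1/2}
   +\frac{2^{-m/2}}{\alpha_m^2}\,\|\1_\cG F\|\\
 &\lesssim 2^{-7(n-m)/8}\,N\,\cE(F)^{1/2}+2^{-m/4}\,\|\1_\cG F\| .
\end{align*}
Both terms are summable in $m$, uniformly in $n$. Inserting them in
\eqref{eq:scales} proves the proposition.
\end{proof}

\subsection{Energy identity}\label{sec:energy}

To prove Proposition~\ref{pro:energy}, we test the equation against a square
integrable approximation of $v$. We obtain it by subtracting a spatial average
from the diagonal entry and discarding configurations that are depleted at a
large scale $\ell$.

For an integer $\ell\ge1$, let $\Lambda_\ell=\{-\ell,\dots,\ell\}^d$. Fix a
Lipschitz function $h:[0,1]\to[0,1]$ that vanishes on $[0,\varsigma^2/4]$ and
equals $1$ on $[\varsigma^2/2,1]$. Put
$\chi=\chi_\ell=h(\Var_{\Lambda_\ell})$. For a kernel $v\in\cD$ with
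$f=v(0)$, define
\[
 f_\ell=\frac1{|\Lambda_\ell|}\sum_{a\in\Lambda_\ell}f\circ\tau_a,\qquad
 \Phi_\ell v=\chi\,(v-f_\ell I),
\]
and
\[
 \mathcal R_\ell(v)=\Re\big(\cE(\Phi_\ell v,v)-i\ip{\Phi_\ell v}{Av}\big).
\]
Thus $\mathcal R_\ell$ is a Hermitian quadratic form, and
$\mathcal R_\ell(v)=\Re\ip{\Phi_\ell v}{Lv}$ for $v\in\dom B$.

\begin{lemma}\label{lem:cutoff}
Uniformly in $\ell\ge1$ and $v\in\cD$,
\[
 \|\Phi_\ell v\|\lesssim\ell\,\cN(v),\qquad
 \cE(\Phi_\ell v)\lesssim\cN(v)^2,\qquad
 |\mathcal R_\ell(v)|\lesssim\cN(v)^2 .
\]
\end{lemma}

\begin{proof}
By homogeneity we may assume that $\cN(v)\le1$ and prove the bounds with $1$
in place of $\cN(v)$.

\emph{The cutoff.} Choose a cube $Q\supset\Lambda_{\ell+1}$ whose side $N$ is a
power of two with $N\le10\ell$. Let $\delta=5^{-d}\varsigma^2/4$ and
$\cG=\{\Var_Q\ge\delta\}$. For $R\subset Q$, formula \eqref{eq:var} gives
$\Var_Q\ge(|R|/|Q|)\Var_R$. Hence $\chi$ and all the $\chi\circ\tau_e$ vanish
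outside $\cG$. A unit shift changes $\Var_{\Lambda_\ell}$ by $O(1/\ell)$. Only
the $O(\ell^{d-1})$ bonds leaving $\Lambda_\ell$ affect $\chi$. An exchange
across one of them changes $\chi$ by $O(\ell^{-d})$ and preserves $\cG$.
Therefore
\begin{equation}\label{eq:chi}
 \chi\le\1_\cG,\qquad
 |\chi\circ\tau_e-\chi|\lesssim\ell^{-1}\1_\cG,\qquad
 \sum_b|\nabla_b\chi|^2\lesssim\ell^{-2}\1_\cG .
\end{equation}

\emph{The diagonal entry.} For $a\in\Lambda_{\ell+1}$, let
$F_a=f\circ\tau_a-f$. Then $\cE(F_a)\le4$. Also, $F_a$ is a sum of $O(\ell)$
terms $(f\circ\tau_e-f)\circ\tau_{a'}$ with $a'\in Q$. Apply
Proposition~\ref{pro:density} to each of these terms, with $F=F_a$. We get
\[
 \|\1_\cG F_a\|^2\lesssim\ell\,\big(\|\1_\cG F_a\|+\ell\big),
\]
and hence $\|\1_\cG F_a\|\lesssim\ell$.

Now let $F$ be any one of the functions
\begin{equation}\label{eq:three}
 f-f_\ell,\qquad (f-f_\ell)\circ\tau_e,\qquad
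 (2\ell+1)(f_\ell\circ\tau_e-f_\ell).
\end{equation}
Each is an average of differences $F_a-F_{a'}$ with
$a,a'\in\Lambda_{\ell+1}$. For the third one, this follows by telescoping in
direction $e$. So $\|\1_\cG F\|\lesssim\ell$ and $\cE(F)\lesssim1$. Another
application of Proposition~\ref{pro:density} gives
\begin{equation}\label{eq:product}
 \E\big[\1_\cG\,|F|\,|v(x)\circ\tau_a|\big]\lesssim\ell
 \qquad\text{for all }x\ne0\text{ and }a\in Q .
\end{equation}
Lemma~\ref{lem:theta}(b) gives
\begin{equation}\label{eq:off}
 \|\1_\cG v^\circ\|^2+\|\1_\cG T_ev^\circ\|^2\lesssim\ell .
\end{equation}

\emph{The first two bounds.} Let $y=v-f_\ell I$. We have shown that
$\|\1_\cG y\|\lesssim\ell$, which proves the first bound. Moreover
$\cE(y)\lesssim1$ and
$\nabla_b(\chi y)=(\chi\circ\sigma_b)\nabla_by+(\nabla_b\chi)y$. By
\eqref{eq:chi},
\[
 \cE(\chi y)\lesssim\cE(y)+\ell^{-2}\|\1_\cG y\|^2\lesssim1 .
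\]

\emph{The third bound.} Write
\[
 \mathcal R_\ell(v)=\Re\cE(\chi y,v)+\Im\ip{\chi y}{A(f_\ell I)}
 +\Im\ip{\chi y}{Ay}.
\]
The first term is $O(1)$ by the second bound. By \eqref{eq:grad}, the second
term has absolute value at most
\[
 \sum_e\E\big[\1_\cG\,|v(e)|\,|f_\ell\circ\tau_e-f_\ell|\big].
\]
This is $O(1)$ by \eqref{eq:product}, applied to the third function in
\eqref{eq:three}.

For the last term, recall that $A$ is self-adjoint and that $\chi$ commutes
with $S_e$ and $V$. Hence
\[
 2i\Im\ip{\chi y}{Ay}=\ip y{(\chi A-A\chi)y}
 =\sum_e\ip y{(\chi\circ\tau_e-\chi)T_ey}.
\]
By \eqref{eq:chi}, this is bounded by a constant times
\[
 \frac1\ell\sum_e\sum_x\E\big[\1_\cG\,|y(x)|\,|y(x-e)\circ\tau_e|\big].
\]
The expectations with $x\notin\{0,e\}$ sum to $O(\ell)$, by \eqref{eq:off} and
the Cauchy--Schwarz inequality. Those with $x=0$ and $x=e$ are $O(\ell)$ by
\eqref{eq:product}, applied to the first and second functions in
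\eqref{eq:three}. So the last term is $O(1)$ as well.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition~\ref{pro:energy}}]
By Lemma~\ref{lem:cutoff}, each $\Phi_\ell$ extends to a bounded map from $\cK$
to $\cH$. By the same lemma and polarization, the $\mathcal R_\ell$ extend to
quadratic forms on $\cK$ that are bounded uniformly in $\ell$. By
\eqref{eq:L1}, the functionals
\[
 v\mapsto\ip r{\Phi_\ell v}=\sum_e\overline{r(e)}\,\E[\chi_\ell\,v(e)]
\]
are also uniformly bounded on $\cK$. We claim that for all $v\in\cK$,
\begin{equation}\label{eq:limits}
 \mathcal R_\ell(v)\to\cE(v)\quad\text{and}\quad
 \ip r{\Phi_\ell v}\to\ip rv\qquad\text{as }\ell\to\infty .
\end{equation}

By uniform boundedness it suffices to check this on the dense subspace
$\dom B$. For such $v$, the mean ergodic theorem gives $f_\ell\to\E f$ in
$L^2(\mu)$. The law of large numbers gives $\chi_\ell\to1$ in probability.
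Thus $\Phi_\ell v\to v-(\E f)I$ in $\cH$. Since $L^*I=0$,
\[
 \mathcal R_\ell(v)=\Re\ip{\Phi_\ell v}{Lv}\longrightarrow\Re\ip v{Lv}=\cE(v).
\]
The second limit follows from $\ip rI=0$. This proves \eqref{eq:limits}.

Finally suppose that $\overline Lv=r$. Choose $v_n\in\dom B$ with $v_n\to v$ in
$\cK$ and $Lv_n\to r$ in $\cH$. For fixed $\ell$, let $n\to\infty$ in
$\mathcal R_\ell(v_n)=\Re\ip{Lv_n}{\Phi_\ell v_n}$. We get
$\mathcal R_\ell(v)=\Re\ip r{\Phi_\ell v}$. Now let $\ell\to\infty$ and use
\eqref{eq:limits}.
\end{proof}

\section{Mean square displacement}\label{sec:msd}

Theorem~\ref{thm:msd} follows from \eqref{eq:kv} and a Green--Kubo formula.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:msd}}]
First let $\psi_0=\delta_0$, and put
$m(t)^2=\sum_x(\kappa\cdot x)^2\E|\psi_t(x)|^2$. Since $\E M^k_s(u)=0$ for all
$u\in\dom B$, the function $s\mapsto\E Z^k_s(e^{-(t-s)L_k}I)$ is constant on
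$[0,t]$. This gives Pillet's formula
\[
 \sum_xe^{ik\cdot x}\E|\psi_t(x)|^2=\ip I{e^{-tL_k}I}.
\]
Fix $t$, take $k=\sqrt\eps\,\kappa$, and expand the right side in a Dyson
series, using $L_k=L-\sqrt\eps\,\Gamma_\eps$. We have $LI=L^*I=0$ and
$\ip I{\Gamma_\eps I}=0$. By \eqref{eq:Gamma},
\[
 \ip I{e^{-tL_k}I}=1-\eps\int_0^t(t-s)\ip J{e^{-sL}J}\,ds+o(\eps).
\]
Hence $m(t)$ is finite, and
\begin{equation}\label{eq:gk}
 m(t)^2=2\Re\int_0^t\ip{y_s}J\,ds,\qquad\text{where}\quad
 y_s=\int_0^se^{-s'L^*}J\,ds' .
\end{equation}
Since $\dot y_s=J-L^*y_s$, we have $\frac d{ds}\|y_s\|^2\le2\Re\ip{y_s}J$.
Therefore $\|y_s\|\le m(s)$.

Take $z=1/t$ and substitute $J=(z+L)u^z$ in the second argument of
\eqref{eq:gk}. Using $L^*y_s=J-\dot y_s$, we obtain
\[
 m(t)^2=2\Re\Big(t\ip J{u^z}-\ip{y_t}{u^z}+z\int_0^t\ip{y_s}{u^z}\,ds\Big).
\]
Let $m^*(t)=\sup_{s\le t}m(s)$. By \eqref{eq:kv},
\[
 m(t)^2=2t\,q(\kappa)+o(t)+o(\sqrt t)\,m^*(t).
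\]
This implies $m^*(t)^2\lesssim t+\sqrt t\,m^*(t)$ for $t\ge1$, and so
$m^*(t)\lesssim\sqrt t$. Consequently
$m(t)^2/t\to2q(\kappa)=\kappa\cdot D\kappa$.

Together with Theorem~\ref{thm:clt}, this shows that $|x|^2/t$ is uniformly
integrable under the measures $\E|(U_t\delta_0)(x)|^2$ as $t\to\infty$. For
finitely supported $\psi_0$, translation invariance gives
\[
 \E|\psi_t(x)|^2\le\sum_{a:\,\psi_0(a)\ne0}\E|(U_t\delta_0)(x-a)|^2 .
\]
So uniform integrability holds for $\psi_0$ too, and Theorem~\ref{thm:clt}
gives the result.
\end{proof}

\appendix

\section{Standard facts about the stirring process}

Both lemmas apply to scalar functions and, entry by entry, to kernels.

\begin{lemma}[Generator and Dirichlet form]\label{lem:core}
The stirring semigroup is self-adjoint on $L^2(\mu)$, with generator $-B$.
Bounded functions that depend on finitely many coordinates of $\eta$ form a
core, and $B=-\gamma\sum_b\nabla_b$ on them. If $\cE(F)=0$, then $F$ depends
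only on $\xi$.
\end{lemma}

\begin{proof}
The operator $\gamma\sum_b\nabla_b$ is essentially self-adjoint on local
functions, and its closure generates the process; see
\cite[Sections~I.3 and~IV.4]{L}. The field $\xi$ is only a parameter here. The
form $\cE$ is closed on $\cD$ by Fatou's lemma. Its operator is a self-adjoint
extension of $-\gamma\sum_b\nabla_b$, so it equals the closure. If $\cE(F)=0$,
then $F$ is invariant under finite permutations of the coordinates of $\eta$,
and the Hewitt--Savage law applies.
\end{proof}

\begin{lemma}[Exchange estimate]\label{lem:exchange}
For $F\in\cD$ and $y,y'\in\Z^d$,
\[
 \|F\circ\sigma_{y,y'}-F\|^2\le\frac8\gamma\,|y-y'|_1\,\cE(F).
\]
\end{lemma}

\begin{proof}
Take a shortest path from $y$ to $y'$. The map $\sigma_{y,y'}$ is a product of
exchanges along this path, in which each bond is used at most twice. Every
exchange preserves $\mu$, so
$\|F\circ\sigma_{y,y'}-F\|\le2\sum_b\|\nabla_bF\|$, where the sum is over the
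bonds of the path. Apply the Cauchy--Schwarz inequality.
\end{proof}

\end{document}
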